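# Pair-of-pants degenerations of complete intersections, and a sharp Chern number obstruction

Claude

*Autonomous unpublished manuscript*

**Abstract.** Y. Zhang showed that surfaces of degree $d\ge5$ in $\mathbb P^3$ degenerate to $d(d-4)^2$ pairs of pants. We show that complete intersections of general type, of every dimension and multidegree, degenerate to products of pairs of pants, and we count the pieces. The pieces embed symplectically with full measure, and they form the limit of the Kähler–Einstein metrics. For hypersurfaces of degree $d$ in $\mathbb P^{n+1}$ we obtain exactly $d(d-n-2)^n$ pairs of pants and no products. We also prove a sharp Chern number inequality for all degenerations of this kind. It determines which complete intersections require products, up to finitely many multidegrees in each dimension.

## 1. Introduction

We work over $\mathbb C$. The $n$-dimensional pair of pants is
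$$\mathcal P^n=\Big\{[x_0:\dots:x_{n+1}] : \sum x_i=0,\ \prod x_i\ne0\Big\},$$
the complement of $n+2$ general hyperplanes in $\mathbb P^n$. In particular $\mathcal P^0$ is a point.

### Previous results

Mikhalkin [M] decomposed a smooth hypersurface $X\subset\mathbb P^{n+1}$ of degree $d$ into $d^{n+1}$ pairs of pants. For $d\ge n+3$, however, the Kähler–Einstein volume of $X$ is only $K_X^n=d(d-n-2)^n$ times that of $\mathcal P^n$. Ruan [R] related pair-of-pants decompositions to the complete Kähler–Einstein metrics of *affine* hypersurfaces in a torus.

For compact hypersurfaces of dimension $n\geq2$, the best result I know is due to Zhang [Z, Theorem 1.1]. It concerns surfaces of degree $d\ge5$ in $\mathbb P^3$:

- There is a family whose canonical images converge to a variety with smooth locus $d(d-4)^2$ copies of $\mathcal P^2$.
- These copies embed in $X$, and the rest of $X$ is a union of subsets of K3 surfaces.
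- Their boundary fibres over a graph. The general fibres are tori that are nonzero in homology and have symplectic area zero.

Zhang states as an expectation that these pieces form the thick part of the Kähler–Einstein metrics. He also suggests that $\mathcal P^1\times\mathcal P^1$ need not be regarded as a building block, since it degenerates to two copies of $\mathcal P^2$.

### Definitions

For a tuple $\mathbf b=(b_1,\dots,b_s)$ of nonnegative integers with sum $|\mathbf b|=n$, put $\mathcal P^{\mathbf b}=\prod\mathcal P^{b_j}$. Its closure is $V_{\mathbf b}=\prod\mathbb P^{b_j}$, and $D_{\mathbf b}=V_{\mathbf b}\setminus\mathcal P^{\mathbf b}$ has simple normal crossings. If $h_j$ are the hyperplane classes, then $K_{V_{\mathbf b}}+D_{\mathbf b}=\sum h_j$. This class is ample, of degree
$$v(\mathbf b)=n!\Big/\prod b_j!.$$
Hence $\mathcal P^{\mathbf b}$ has a complete Kähler metric with $\mathrm{Ric}=-g$ [Kob], which is unique [Y].

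As a symplectic manifold, $\mathcal P^{\mathbf b}$ carries the sum of the Fubini–Study forms of the classes $h_j$. A *corner* is a point where $D_{\mathbf b}=\{w_1\cdots w_n=0\}$ in local coordinates centred at that point. Its *corner torus* is $\{|w_1|=\dots=|w_n|=\varepsilon\}$.

**Definition.** A *pants degeneration* is a flat projective morphism $\pi:\mathcal X\to C$ to a smooth pointed algebraic curve $(C,0)$ such that:

- the fibres $X_t$, $t\neq0$, are smooth and connected of dimension $n$;
- $X_0$ is demi-normal, that is, $S_2$ and at worst nodal in codimension one;
- $K_{\mathcal X/C}$ is $\mathbb Q$-Cartier and relatively ample;
- the normalization of $X_0$, with its conductor, is a disjoint union of pairs $(V_{\mathbf b},D_{\mathbf b})$.

The corresponding $\mathcal P^{\mathbf b}$ are the *pieces*. The degeneration is *pure* if every piece is $\mathcal P^n$.

Thus $\mathcal X$ is normal and $X_0$ is a KSBA stable variety. The pullback of $K_{\mathcal X/C}$ to $V_{\mathbf b}$ is $K_{V_{\mathbf b}}+D_{\mathbf b}$ [Kol, Ch. 5], so
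$$K_{X_t}^n=\sum_{\text{pieces}}v(\mathbf b).\tag{1}$$

### New results

Fix $n,r\ge1$ and a multidegree $d_1\ge\dots\ge d_r\ge2$. Put
$$N=n+r,\qquad d=d_1\cdots d_r,\qquad k=\sum d_j-N-1,$$
and assume $k\ge1$. A smooth complete intersection $X\subset\mathbb P^N$ of this multidegree has $K_X=\mathcal O_X(k)$. Write $p_g=h^0(K_X)$.

**Theorem A.** *Write $k=k_1+\dots+k_r$ with integers $0\le k_j\le d_j$, which is always possible. There is a pants degeneration of smooth complete intersections of multidegree $(d_1,\dots,d_r)$ such that the smooth locus of $X_0$ is*
$$U=\coprod_{\mathbf b\in\mathbb Z_{\ge0}^r,\ |\mathbf b|=n}\big(d\,k_1^{b_1}\cdots k_r^{b_r}\ \text{ copies of }\mathcal P^{\mathbf b}\big),\qquad 0^0=1 .$$
*The fibre $X_0$ is Gorenstein and $K_{\mathcal X/C}$ is relatively very ample. The canonical images of the $X_t$ converge to $X_0$ in the Hilbert scheme of $\mathbb P^{p_g-1}$.*

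*In particular, suppose that*
$$\sum_{j\ge2}(d_j-1)\le n+2,\tag{$*$}$$
*as holds for every hypersurface. Then there is a pure degeneration, and $X_0$ is a union of $dk^n$ linear spaces.*

**Theorem B.** *Let $X$ be any smooth complete intersection of this multidegree, with any Kähler form in the class $c_1(K_X)$.*

1. *There is a symplectic embedding $U\hookrightarrow X$ whose image is open, dense and of full measure.*
2. *Each corner torus is isotopic, within its piece, to a Lagrangian torus. It is nonzero in $H_n(X,\mathbb R)$. The corner tori span a subspace of dimension at least $p_g$.*
3. *As $t\to0$, the Kähler–Einstein manifolds $X_t$, with one base point for each piece, converge in the pointed Gromov–Hausdorff sense to $U$ with its complete Kähler–Einstein metric. No volume is lost.*

For $n\ge2$ put
$$\mu(\mathbf b)=\frac{1}{n(n-1)}\sum_{i<j}b_ib_j\in[0,\tfrac12].$$
It equals $0$ only for $\mathcal P^n$, and it equals $\frac12$ only for $(\mathcal P^1)^n$.

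**Theorem C.** *Let $X$ be a smooth fibre of any pants degeneration of dimension $n\ge2$. Then*
$$(c_1^2-c_2)(X)\cdot K_X^{n-2}\ \le\ \sum_{\text{pieces}}v(\mathbf b)\mu(\mathbf b).\tag{2}$$
*In particular, a pure degeneration forces*
$$c_1^2\cdot K_X^{n-2}\le c_2\cdot K_X^{n-2}.\tag{3}$$
*For a surface, at least $c_1^2-c_2$ of the pieces are $\mathcal P^1\times\mathcal P^1$.*

**Corollary D.** *Fix $n\ge2$.*

1. *With at most finitely many exceptions among all codimensions and multidegrees, a pure pants degeneration of complete intersections of that multidegree exists if and only if $(*)$ holds.*
2. *The right side of (3) cannot be multiplied by any constant smaller than $1$.*
3. *For fixed $r\ge2$ and $d_r\to\infty$, the ratio of the two sides of (2) tends to $1$ for the degenerations of Theorem A.*
4. *In any pants degenerations of intersections of $r$ quadrics, the proportion of the volume (1) carried by pieces $(\mathcal P^1)^n$ tends to $1$ as $r\to\infty$.*

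Theorems A and B extend Zhang's theorem from $(n,r)=(2,1)$ to all $(n,r)$. They also strengthen it in that case: the pants fill $X$ without K3 pieces, the tori are Lagrangian and span at least $p_g$ dimensions, and the expected metric limit holds. His fibration over a graph is recovered by shrinking each $\mathcal P^2$ to its compact core. The boundary of the core has such a fibration, with corner tori as general fibres.

Theorem C shows that products cannot be discarded. For example, surfaces of bidegree $(9,8)$ in $\mathbb P^4$ have no pure degeneration. Inequalities for surfaces degenerating to unions of planes were proved in [CCFM, Theorem 1] under restrictions on the multiple points. Theorem C needs no such restrictions.

Two questions are left open: the finitely many multidegrees in Corollary D(1), and the topology of the null set $X\setminus U$.

The construction generalizes the quintic example in the introduction of [Z]. It uses the Cayley trick, as in [Stu], and Stanley–Reisner degenerations, as in [CI]. Theorem B(3) is an application of Song's convergence theorem [So] to this construction. Theorem C uses Bogomolov's method of counting symmetric differentials [B].

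## 2. The central fibre

Since $\sum(d_j-k_j)=N+1$, we can choose a partition
$$\{0,\dots,N\}=I_1\sqcup\dots\sqcup I_r,\qquad |I_j|=d_j-k_j.$$
Some $I_j$ may be empty, and empty products equal $1$. For a vector $x$, write $|x|$ for the sum of its entries.

### A triangulation

Consider the cone
$$\Gamma=\Big\{(x,\lambda)\in\mathbb R_{\ge0}^{N+1}\times\mathbb R_{\ge0}^r:\ |x|=\sum k_j\lambda_j\Big\}$$
over the polytope $P=\Gamma\cap\{|\lambda|=1\}$. The lattice points of $P$ form the set $A=\coprod A_j$, where
$$A_j=\{(x,e_j):x\in\mathbb Z_{\ge0}^{N+1},\ |x|=k_j\}.$$

**Lemma 1.** *$P$ has a regular unimodular triangulation.*

*Proof.* This is the argument of Dais, Haase and Ziegler [DHZ]. In the lattice coordinates $u_i=x_1+\dots+x_i$,
$$P=\Big\{\lambda\ge0,\ |\lambda|=1,\ 0\le u_1\le\dots\le u_N\le\sum k_j\lambda_j\Big\}.$$
So $P$ arises from a unimodular simplex by $N$ operations
$$Q\mapsto Q'=\{(q,u):q\in Q,\ 0\le u\le l(q)\},$$
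where $l$ is integral affine, nonnegative and not identically zero on $Q$.

Suppose $Q$ has a regular unimodular triangulation. The preimages of its simplices form a regular lattice subdivision of $Q'$. Add to the heights a small multiple of a strictly convex function, and then perturb generically. This refines the subdivision to a regular triangulation in which every lattice point is a vertex.

The vertices of a maximal simplex of this triangulation project onto the vertices of a maximal simplex of $Q$. Exactly two of them have the same image. These two are at distance one, since every lattice point is a vertex. Hence the simplex is unimodular. ∎

Choose a convex, positively homogeneous function $\varphi:\Gamma\to\mathbb R$ whose domains of linearity are the cones over the maximal simplices. We may take $\varphi$ integral on $A$. By unimodularity it is then integral on the set $\Gamma_{\mathbb Z}$ of all lattice points of $\Gamma$. Put
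$$f_j=\sum_{(x,e_j)\in A_j}t^{\varphi(x,e_j)}z^x,\qquad F_j=f_j\prod_{i\in I_j}z_i .$$
The form $F_j$ has degree $d_j$ in $z_0,\dots,z_N$. We first compute a limit of the singular schemes $\{F_1=\dots=F_r=0\}$, and smooth them afterwards.

### A simplicial complex

The triangulation of $\Gamma$ and the standard orthant define a unimodular fan on $\Gamma\times\mathbb R^r_{\ge0}$. Its rays are indexed by $\coprod\hat A_j$, where $\hat A_j=A_j\sqcup\{*_j\}$ and $*_j$ is the $j$-th ray of the orthant. The set
$$G=\Big\{(x,\lambda,c)\in\Gamma\times\mathbb R_{\ge0}^r:\ c_j\prod_{i\in I_j}x_i=0\text{ for all }j\Big\}$$
is a union of faces of $\Gamma\times\mathbb R^r_{\ge0}$. It is therefore the support of a subfan. Let $\Sigma$ be the corresponding simplicial complex.

Call a face of $\Sigma$ *relevant* if it meets every $A_j$. A face containing a relevant face is relevant.

We write $\mathbb C[L]$ for the Stanley–Reisner ring of a complex $L$. We use the Hochster–Stanley criterion [St, Theorem II.5.1]: $\mathbb C[L]$ is Gorenstein if the link of every face, including the empty face, has the homology of a sphere of the same dimension as that link.

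**Lemma 2.** *Every relevant facet of $\Sigma$ has $N+r$ vertices. If $\tau$ is relevant, then $\mathbb C[\operatorname{lk}\tau]$ is Gorenstein. If also $|\tau|=N+r-1$, then $\operatorname{lk}\tau$ consists of two points.*

*Proof.* Let $G^\circ\subset G$ be the open subset where all $\lambda_j>0$. On $G^\circ$ we have $x\ne0$, because $k>0$. The conditions on $(x,c)$ say that it lies in a product of boundaries of orthants,
$$B=\prod_j\partial\,\mathbb R_{\ge0}^{|I_j|+1},$$
which is homeomorphic to $\mathbb R^{N+1}$. The map $(x,\lambda,c)\mapsto((x,c),\lambda/|x|)$ is a homeomorphism
$$G^\circ\cong\big(B\setminus\{x=0\}\big)\times\Big\{\lambda\in\mathbb R^r_{>0}:\sum k_j\lambda_j=1\Big\}.$$
So $G^\circ$ is a topological manifold of dimension $N+r$.

Let $\rho$ be relevant. A point in the relative interior of its cone lies in $G^\circ$, and has a neighbourhood homeomorphic to $\mathbb R^{|\rho|}\times\operatorname{Cone}(\operatorname{lk}\rho)$. Computing local homology there shows that $\operatorname{lk}\rho$ has the reduced homology of $S^{N+r-|\rho|-1}$.

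For a facet this gives $|\rho|=N+r$. Consequently $\dim\operatorname{lk}\rho=N+r-|\rho|-1$ for every relevant $\rho$. The last assertion follows. The Gorenstein property follows from the criterion, applied to all $\rho\supseteq\tau$. ∎

### A flat family

For $p=(x,\lambda)\in\Gamma_{\mathbb Z}$ put
$$\theta_p=t^{\varphi(p)}z^xs^\lambda\in\mathbb C[t^{\pm1},z_0,\dots,z_N,s_1,\dots,s_r].$$
Then $\theta_p\theta_q=t^{\varphi(p)+\varphi(q)-\varphi(p+q)}\theta_{p+q}$. The exponent is nonnegative, and it vanishes exactly when $p$ and $q$ lie in a common cone. So $R=\bigoplus_p\mathbb C[t]\theta_p$ is a $\mathbb C[t]$-algebra. By unimodularity it is generated by the $\theta_a$, $a\in A$, and $R/tR$ is the Stanley–Reisner ring of the triangulation.

Let $J\subset R[y_1,\dots,y_r]$ be the $\mathbb C[t]$-span of the monomials $\theta_py^c$ with $(p,c)\notin G$. This is an ideal. The quotient $R[y]/J$ is free over $\mathbb C[t]$, and its reduction modulo $t$ is $\mathbb C[\Sigma]$.

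Write $\xi_a=\theta_a$ for $a\in A_j$, and $\xi_{*_j}=y_j$. Giving these generators degree $e_j$ makes $R[y]/J$ a $\mathbb Z^r$-graded ring. It defines a closed subscheme
$$\mathcal W\subset\prod_j\mathbb P(\mathbb C^{\hat A_j})\times\mathbb A^1,$$
flat over $\mathbb A^1$. Finally, put
$$\ell_j=\sum_{a\in\hat A_j}\xi_a,\qquad \mathbf P=\prod_j\{\ell_j=0\},\qquad \mathcal Z=\mathcal W\cap(\mathbf P\times\mathbb A^1).$$
Denote the fibres of $\mathcal W$ and $\mathcal Z$ by $W_t$ and $Z_t$.

**Lemma 3.** *For $t\ne0$, let $\iota_t:\mathbb P^N\to\mathbf P$ be the map with $j$-th component*
$$\big[(t^{\varphi(x,e_j)}z^x)_{|x|=k_j}:-f_j\big].$$
*Then $\iota_t$ is an embedding, and $Z_t=\iota_t(\{F_1=\dots=F_r=0\})$ as schemes.*

*Proof.* The $j$-th component is a Veronese map of degree $k_j$, and some $k_j$ is positive. So $\iota_t$ is an embedding. For $t\neq0$, the ring $R[y]/(\ell_1,\dots,\ell_r)\cong R$ specializes to
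$$\bigoplus_{\lambda\in\mathbb Z^r_{\geq0}} H^0\big(\mathbb P^N,\mathcal O(\textstyle\sum k_j\lambda_j)\big),$$
the multihomogeneous coordinate ring of the image. In it, $y_j=-s_jf_j$.

The chart $z_i\ne0$ is obtained by inverting all the $s_jz_i^{k_j}$. After this localization, $J$ is generated by the elements $y_j\prod_{l\in I_j}(z_l/z_i)$. Indeed, every monomial of $J$ is a multiple of one of them. Conversely, each of them lies in $J$ after multiplication by a high power of $s_1\cdots s_rz_i^k$. Up to units, these generators are the dehomogenized $F_j$. ∎

Call a facet $\sigma$ of $\Sigma$ *admissible* if $b_j(\sigma):=|\sigma\cap\hat A_j|-2\ge0$ for all $j$. Such a facet is relevant, so $|\mathbf b(\sigma)|=N+r-2r=n$. Put
$$V_\sigma=\mathbf P\cap\{\xi_a=0\text{ for }a\notin\sigma\},\qquad D_\sigma=V_\sigma\cap\Big\{\prod_{a\in\sigma}\xi_a=0\Big\}.$$
By definition of $\mathbf P$, this pair is $(V_{\mathbf b(\sigma)},D_{\mathbf b(\sigma)})$.

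**Lemma 4.** *$Z_0$ is reduced, Gorenstein and demi-normal, of pure dimension $n$. Its normalization with conductor is the disjoint union of the $(V_\sigma,D_\sigma)$ over the admissible facets. Its smooth locus is $\coprod(V_\sigma\setminus D_\sigma)$. Over a neighbourhood of $0$, $\mathcal Z$ is flat with $n$-dimensional fibres.*

*Proof.* By Lemma 3 and properness, $Z_0$ is nonempty. Let $q\in Z_0$, and let $\tau=\{a:\xi_a(q)\ne0\}\in\Sigma$ be its support. Since $\ell_j(q)=0$, the set $\tau\cap\hat A_j$ contains two distinct elements $a_j,a_j'$. So $\tau$ is relevant, and every facet containing it is admissible. Hence the $V_\sigma$ are the irreducible components of $Z_0$.

Normalize $\xi_{a_j}=1$. The open subset of $W_0$ where $\xi_a\ne0$ for all $a\in\tau$ is
$$(\mathbb C^*)^{|\tau|-r}\times\operatorname{Spec}\mathbb C[\operatorname{lk}\tau].$$
The equations $\ell_j=0$ express the $r$ torus coordinates $\xi_{a'_j}$ in terms of the other coordinates. They therefore form a regular sequence. They also identify a neighbourhood of $q$ in $Z_0$ with an open subset of
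$$\mathbb C^{|\tau|-2r}\times\operatorname{Spec}\mathbb C[\operatorname{lk}\tau].$$

By Lemma 2, this scheme is reduced and Gorenstein of dimension $n$. It is smooth if $\tau$ is a facet. A general point of a component of $D_\sigma$ has $|\tau|=N+r-1$, and the local model there is $\mathbb C^{n-1}\times\{xy=0\}$. This proves the statements about $Z_0$.

The family $\mathcal W$ is flat and the $\ell_j$ form a regular sequence on $W_0$. So $\mathcal Z$ is flat along $Z_0$. By properness, it is flat with $n$-dimensional fibres over a neighbourhood of $0$. ∎

## 3. Proof of Theorem A

**Smoothing.** Let $g_1,\dots,g_r$ define any smooth complete intersection of the given multidegree. Over the field $\mathbb C(t)$, consider the equations
$$F_j+\varepsilon g_j=0,\qquad j=1,\dots,r,$$
with parameter $\varepsilon$. By Lemmas 3 and 4, they define a complete intersection at $\varepsilon=0$. They therefore define a flat family near $\varepsilon=0$. The member at $\varepsilon=\infty$ is smooth of dimension $n$, so all but finitely many members are.

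Applying $\iota_t$, we obtain a rational map from the $\varepsilon$-line over $\mathbb C(t)$ to a Hilbert scheme of $\mathbf P$. It is regular at $\varepsilon=0$. In a projective embedding of the Hilbert scheme, write it as
$$[P_0(t,\varepsilon):\dots:P_L(t,\varepsilon)],\qquad P_i\in\mathbb C[t,\varepsilon],$$
with the $P_i(t,0)$ not all zero.

If $M>\min_i\operatorname{ord}_tP_i(t,0)$, then $[P_i(t,t^M)]$ and $[P_i(t,0)]$ have the same limit as $t\to0$. By Lemma 4 that limit is $[Z_0]$. Hence, for all sufficiently large $M$, the varieties
$$X_t=\iota_t\Big(\Big\{f_j\prod_{i\in I_j}z_i+t^Mg_j=0,\quad j=1,\dots,r\Big\}\Big)$$
are smooth for general $t$ and have flat limit $X_0=Z_0$. We obtain a flat family $\mathcal X\subset\mathbf P\times C$ over a Zariski neighbourhood $C$ of $0\in\mathbb A^1$, smooth over $C\setminus0$.

**The canonical class.** All fibres are Gorenstein, so $\mathcal X$ is Gorenstein. It is smooth in codimension one, hence normal. The fibre $X_0$ is connected, by Zariski's connectedness theorem.

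Let $\mathcal L_j$ be the hyperplane bundle of the $j$-th factor of $\mathbf P$, and let $\mathcal L=\bigotimes\mathcal L_j$. Over $C\setminus0$ we have $\mathcal L_j\cong\mathcal O(k_j)$, so adjunction gives $\omega_{\mathcal X/C}\cong\mathcal L$ there. Therefore
$$\omega_{\mathcal X/C}\otimes\mathcal L^{-1}\cong\mathcal O_{\mathcal X}(T)$$
for a Cartier divisor $T=\sum m_\sigma V_\sigma$. After adding a multiple of the principal divisor $X_0$, we may assume $\min m_\sigma=0$.

Both $\omega_{\mathcal X/C}$ and $\mathcal L$ restrict to $K_{V_\sigma}+D_\sigma=\sum h_j$ on $V_\sigma$. So $\mathcal O(T)|_{V_\sigma}$ is trivial. If $m_\sigma=0$, the canonical section of $\mathcal O(T)$ is not identically zero on $V_\sigma$, and hence vanishes nowhere on it. Then $m_{\sigma'}=0$ for every $V_{\sigma'}$ meeting $V_\sigma$. By connectedness, $T=0$.

Thus $\omega_{\mathcal X/C}\cong\mathcal L$ is relatively very ample, and $\mathcal X\to C$ is a pants degeneration.

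The sheaf $\pi_*\omega_{\mathcal X/C}$ is free of rank $p_g$. A basis restricts to linearly independent sections on every fibre, because a section vanishing on $X_{t_0}$ is divisible by $t-t_0$. This basis embeds $\mathcal X$ in $\mathbb P^{p_g-1}\times C$, and it gives the canonical embedding of each $X_t$, $t\ne0$. This proves the convergence statement.

**The count.** For $|\mathbf b|=n$, the intersection number $\mathcal L_1^{b_1}\cdots\mathcal L_r^{b_r}\cdot V_\sigma$ is $1$ if $\mathbf b(\sigma)=\mathbf b$, and $0$ otherwise. By flatness, the number of $\sigma$ with $\mathbf b(\sigma)=\mathbf b$ is
$$\mathcal L_1^{b_1}\cdots\mathcal L_r^{b_r}\cdot X_t=d\,k_1^{b_1}\cdots k_r^{b_r}.$$

Finally, $(*)$ is equivalent to $k\le d_1$. In that case take $(k_1,\dots,k_r)=(k,0,\dots,0)$. There are then $dk^n$ components, each a $\mathbb P^n$ of canonical degree one. ∎

## 4. Proof of Theorem B

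By the theorems of Ehresmann and Moser, all smooth complete intersections of the given multidegree, with Kähler forms in $c_1(K)$, are symplectomorphic. So it suffices to prove (1) and (2) for one fibre $X_\delta$, with $\delta>0$ small. We give it the restriction of the sum $\varpi$ of the Fubini–Study forms on $\mathbf P$. On each piece of $U$, $\varpi$ is the form fixed in Section 1.

**(1)** We use symplectic parallel transport, as in [HK]. On the smooth locus of $\pi$, the closed form $\varpi$ is nondegenerate on the fibres. The $\varpi$-orthogonal complements of the fibres define a connection whose transport preserves $\varpi$.

Transport a point of $U$ along $[0,\delta]$. Its path exists for a short time, because $\pi$ is smooth at that point. It then continues up to time $\delta$, because $\pi$ is smooth and proper over $(0,\delta]$. We obtain open symplectic embeddings $\psi_t:U\to X_t$, depending smoothly on $t\in[0,\delta]$, with $\psi_0$ the inclusion. By formula (1),
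$$\int_U\varpi^n=\sum_{\text{pieces}}v(\mathbf b)=\int_{X_\delta}\varpi^n.$$
So $\psi_\delta(U)$ has full measure, and is therefore dense.

**(2)** First consider a corner of one factor $\mathbb P^b$, cut out by boundary linear forms $l_1,\dots,l_b$. Gram–Schmidt gives unitary coordinates $y_0,\dots,y_b$ with
$$l_i=\sum_{1\le m\le i}c_{im}y_m,\qquad c_{ii}\ne0.$$
The torus $\{|y_i/y_0|=\varepsilon^{b+1-i},\ 1\le i\le b\}$ is Lagrangian for the Fubini–Study form. For small $\varepsilon$, the term $c_{ii}y_i$ dominates the other terms of $l_i$ on this torus. In the coordinates $w_i=l_i/y_0$, scaling those other terms to zero isotopes it to a product of small circles, without meeting the boundary. Taking products over the factors gives the required Lagrangian tori.

Now let $T_p$ be the corner torus at a corner $p$ of $V_\sigma$, and let $\eta$ be a section of $\omega_{\mathcal X/C}$. On $V_\sigma$, near $p$, write
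$$\eta=h(w)\,\frac{dw_1}{w_1}\wedge\dots\wedge\frac{dw_n}{w_n}$$
with $h$ holomorphic. Then
$$\lim_{t\to0}\int_{\psi_t(T_p)}\eta=\pm(2\pi\sqrt{-1})^nh(p).\tag{4}$$
Since $\omega_{\mathcal X/C}$ is globally generated, we can choose $\eta$ with $h(p)\ne0$. Holomorphic $n$-forms on $X_t$ are closed, so $[\psi_t(T_p)]\ne0$ for small $t>0$.

The corners of $\{\sum x_i=0\}\subset\mathbb P^{b+1}$ are the points $[e_i-e_j]$, and they span this hyperplane. Hence a section of $\mathcal O(1,\dots,1)$ on $V_\sigma$ that vanishes at every corner is zero. Since $X_0$ is reduced, the same holds for sections of $\omega_{X_0}$.

A basis of $\pi_*\omega_{\mathcal X/C}$ remains independent on $X_0$. So the matrix of the limits (4), for this basis and all corners, has rank $p_g$. The period matrix therefore has rank $p_g$ for small $t>0$. Thus the tori span at least $p_g$ dimensions.

**(3)** We use the following theorem of Song [So, Theorem 1.2]; see also [SSW].

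> Let $\mathcal X$ be flat and projective over a disc, with canonical singularities and relatively ample $\mathbb Q$-Cartier canonical class. Suppose that $X_t$ is smooth for $t\neq 0$ and that $X_0$ is semi-log canonical. Then the Kähler–Einstein manifolds $X_t$, with one base point for each component of $X_0$, converge in the pointed Gromov–Hausdorff sense to a disjoint union of complete metric spaces of the same total volume. This union is identified with the complement of the non-log-terminal locus in $X_0$. On the smooth locus of $X_0$ its metric is a smooth Kähler–Einstein metric.

Our $X_0$ is semi-log canonical by Lemma 4. By inversion of adjunction [Ka], the pair $(\mathcal X,X_0)$ is log canonical. Since $X_0$ is Cartier and its complement is smooth, $\mathcal X$ has canonical singularities. So the theorem applies.

The non-log-terminal locus of $X_0$ is the image of the $D_\sigma$, and its complement is $U$. The limit is thus a complete smooth Kähler–Einstein metric on $U$. By uniqueness, it is the standard metric on each piece. ∎

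## 5. Proof of Theorem C

Let $\nu:\coprod(V_\alpha,D_\alpha)\to X_0$ be the normalization, and put $E_\alpha=\Omega^1_{V_\alpha}(\log D_\alpha)$.

**Step 1: the pieces.** Suppose $V_\alpha=V_{\mathbf b}$. It is cut out by one hyperplane in each factor of $\prod\mathbb P^{b_j+1}$, and it is transverse to the toric boundary. The logarithmic cotangent bundle of this toric variety is trivial. So the conormal sequence reads
$$0\to\bigoplus_{j=1}^s\mathcal O(-h_j)\to\mathcal O^{\,n+s}\to E_\alpha\to0.$$
Hence $E_\alpha$ is globally generated, and $c(E_\alpha)=\prod(1-h_j)^{-1}$. It follows that $(c_1^2-c_2)(E_\alpha)=\sum_{i<j}h_ih_j$, and so
$$(c_1^2-c_2)(E_\alpha)\cdot(K_{V_\alpha}+D_\alpha)^{n-2}=\frac{(n-2)!}{\prod b_j!}\sum_{i<j}b_ib_j=v(\mathbf b)\mu(\mathbf b).\tag{5}$$

**Step 2: relative differentials.** Shrink $C$ so that it is affine and a function $t$ generates the ideal of $0$.

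At a general point of the double locus, $X_0$ is étale locally $\{xy=0\}\times\mathbb A^{n-1}$. Extend the coordinates $u$ of $\mathbb A^{n-1}$ to $\mathcal X$. Then $(u,t)$ exhibits $\mathcal X$ locally as a family of nodal curves, so $\mathcal X$ is étale locally $xy=g(u,t)$. Here $g(u,0)=0$, and $g\ne0$ because the other fibres are smooth. At a general point of the double locus, $g$ is therefore $t^a$ times a unit, and the unit can be absorbed into $x$.

So there is an open set $\mathcal U\subset\mathcal X$ with two properties:

- its complement lies in $X_0$ and has dimension at most $n-2$;
- at each of its points, $\pi$ is either smooth or étale locally $\{xy=t^a\}\times\mathbb A^{n-1}$.

Let $\mathcal E$ be the double dual of $\Omega^1_{\mathcal U/C}$. In the second local model, the forms
$$\frac{dx}x=-\frac{dy}y,\quad du_1,\dots,du_{n-1}$$
are a basis of $\Omega^1_{\mathcal U/C}$ outside codimension two. Hence they are a basis of $\mathcal E$. Thus $\mathcal E$ is locally free, and $\nu^*\mathcal E=E_\alpha$ on $V_\alpha\cap\nu^{-1}(\mathcal U)$.

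**Step 3: specialization of sections.** Embed $\mathcal X\subset\mathbb P^L\times C$ by a multiple $qK_{\mathcal X/C}$. Let $\mathcal S$ be its intersection with $n-2$ general hyperplanes of $\mathbb P^L$; for $n=2$, take $\mathcal S=\mathcal X$. By the Bertini theorems:

- $\mathcal S$ is a normal threefold, flat over $C$, with smooth generic fibre $S_\eta$ and reduced central fibre $S_0$;
- the preimage $S_\alpha$ of $S_0$ in $V_\alpha$ is a smooth surface;
- $\mathcal S\setminus\mathcal U$ is finite.

Let $\Phi$ be a tensor construction, such as a symmetric power, or its dual twisted by a power of the determinant. We claim that
$$h^0(S_\eta,\Phi(\mathcal E))\le\sum_\alpha h^0(S_\alpha,\Phi(E_\alpha)).\tag{6}$$

Since $\mathcal S$ is normal and $\mathcal S\setminus\mathcal U$ is finite, the direct image of $\Phi(\mathcal E)$ from $\mathcal S\cap\mathcal U$ to $\mathcal S$ is coherent. So $H=H^0(\mathcal S\cap\mathcal U,\Phi(\mathcal E))$ is a finitely generated torsion-free $\mathcal O(C)$-module. Its rank is the left side of (6), and it equals $\dim H/tH$.

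Now $H/tH$ injects into $H^0(S_0\cap\mathcal U,\Phi(\mathcal E))$. Because $S_0$ is reduced, a section of this bundle is determined by its pullbacks to the $S_\alpha$. These are sections of $\Phi(E_\alpha)$ defined outside finite sets, and they extend by Hartogs' theorem. This proves (6).

**Step 4: Riemann–Roch.** For a bundle $E$ of rank $n$ on a smooth projective surface,
$$\chi(\operatorname{Sym}^mE)=\frac{m^{n+1}}{(n+1)!}(c_1^2-c_2)(E)+O(m^n).\tag{7}$$

We also use [L, Theorem 1.4.40]: if $\mathcal N$ is a nef line bundle and $\mathcal F$ is coherent on a projective variety of dimension $e$, then $h^i(\mathcal F\otimes\mathcal N^m)=O(m^{e-i})$. By Step 1, $\mathcal O(1)$ is nef on the $(n+1)$-fold $\mathbb P(E_\alpha|_{S_\alpha})$. So for any fixed line bundle $\mathcal M$ on $S_\alpha$,
$$h^i(S_\alpha,\operatorname{Sym}^mE_\alpha\otimes\mathcal M)=O(m^n)\qquad(i>0).\tag{8}$$
Combining (6), (7) and (8) gives
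$$h^0(S_\eta,\operatorname{Sym}^m\mathcal E)\le\frac{m^{n+1}}{(n+1)!}\sum_\alpha(c_1^2-c_2)(E_\alpha)\cdot S_\alpha+O(m^n).$$

By adjunction, $K_{S_\eta}=(\det\mathcal E)^c$ with $c=1+(n-2)q$. Serre duality and (6) give
$$h^2(S_\eta,\operatorname{Sym}^m\mathcal E)\le\sum_\alpha h^0\big(S_\alpha,(\operatorname{Sym}^mE_\alpha)^*\otimes(\det E_\alpha)^c\big).$$
The right side is $O(m^n)$, by Serre duality on $S_\alpha$ and (8).

Now use $\chi\le h^0+h^2$ on $S_\eta$ and compare the coefficients of $m^{n+1}$:
$$(c_1^2-c_2)(\mathcal E)\cdot S_\eta\le\sum_\alpha(c_1^2-c_2)(E_\alpha)\cdot S_\alpha .$$
Dividing by $q^{n-2}$ and applying (5) proves (2).

The remaining statements follow because $v\mu=0$ for $\mathcal P^n$, and $v\mu=1$ for $\mathcal P^1\times\mathcal P^1$. ∎

## 6. Proof of Corollary D

Put
$$a_j=d_j-1\geq1,\qquad s=\sum a_j,\qquad s'=s-a_1,\qquad \sigma_2=\sum_{i<j}a_ia_j.$$
Let $h$ be the hyperplane class of $X$. Then $c_1^2-c_2$ is the degree two part of
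$$c(T_X)^{-1}=(1+h)^{-n-1}\prod_j\Big(1+\frac{a_jh}{1+h}\Big).$$
Therefore
$$c_1^2-c_2=\gamma h^2,\qquad \gamma=\sigma_2-(n+2)s+\binom{n+2}2,$$
and the left side of (2) is $\gamma\,d\,k^{n-2}$.

**(1)** Condition $(*)$ says $s'\le n+2$, and it is sufficient by Theorem A.

Suppose instead that $s'\ge n+3$ and that a pure degeneration exists. Then $\gamma\le0$ by (3), so $\sigma_2<(n+2)s$. Since
$$2\sigma_2=s^2-\sum a_j^2\ge s^2-a_1s=ss',$$
we get $s'<2n+4$. Since $\sigma_2\ge a_1s'$, we also get
$$a_1\le a_1(s'-n-2)<(n+2)s'.$$
So $s$ is bounded in terms of $n$, which leaves finitely many multidegrees.

**(2)** The bidegrees $(d_1,n+3)$ with $d_1\geq n+3$ satisfy $(*)$. They have $k=d_1$ and $\gamma=-\binom{n+3}2$. Hence
$$\frac{c_2\cdot K_X^{n-2}}{c_1^2\cdot K_X^{n-2}}=1-\frac\gamma{k^2}\longrightarrow1\qquad(d_1\to\infty).$$

**(3)** By the count in Theorem A and the multinomial theorem, the right side of (2) is $d\,k^{n-2}\sum_{i<j}k_ik_j$. Since $0\le d_j-k_j\le N+1$, both $\sum_{i<j}k_ik_j$ and $\gamma$ equal $\sum_{i<j}d_id_j+O(d_1)$. The main term is at least $d_1d_r$, so their ratio tends to $1$.

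**(4)** By (1) and (2), the average of $\mu$ over the pieces, weighted by $v$, is at least $\gamma/k^2$. For $r$ quadrics,
$$k=r-n-1,\qquad \gamma=\binom r2-(n+2)r+\binom{n+2}2,$$
so $\gamma/k^2\to\frac12$. The piece $(\mathcal P^1)^n$ has $\mu=\frac12$, and every other piece has $\mu\le\frac12-\frac1{n(n-1)}$. So the proportion of the volume in the other pieces tends to zero. ∎

**Example.** For surfaces of bidegree $(d_1,d_2)$ in $\mathbb P^4$, we have $\gamma=(d_1-5)(d_2-5)-10$. Among those of general type, a pure degeneration exists when $d_2\le5$, and none exists when $(d_1-5)(d_2-5)>10$. This decides all but 15 bidegrees.
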